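# Small Markoff triples and ergodicity on complex character varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the action of the mapping class group of a closed surface of genus at least two on its $\mathrm{PSL}(2,\mathbf C)$ character variety. In either component, let $\mathcal E$ be the closure of the set of characters which violate the first of Bowditch's Q-conditions. We prove that the characters whose orbit is dense in $\mathcal E$ form a non-empty open subset of the character variety. The action on this subset is ergodic, and its only invariant Radon measures are the multiples of the symplectic volume. The same holds for every subgroup of finite index. This establishes the ergodic half of Goldman's conjectural picture on an open dense subset of $\mathcal E$, in every genus.

## 1. Introduction

In [G4] Goldman proved that the mapping class group of a surface acts ergodically on its $\mathrm{SU}(2)$ character variety. Pickrell and Xia [PiX] extended this to all compact connected groups. For $\mathrm{PSL}(2,\mathbf R)$ there are results of Marché and Wolff [MW] in genus two, and recent work such as [JR] and [W]. For $\mathrm{PSL}(2,\mathbf C)$ the expected picture goes back to Goldman [G5]; see also the surveys [Ca] and [CMS]. The action is properly discontinuous on quasifuchsian space, and should be ergodic on the rest of each component.

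The proper part of the action is best understood for the one-holed torus. Bowditch [Bo] and Tan, Wong and Zhang [TWZ] used Markoff maps to show that the Q-conditions define an open set. By [TWZ], the action on this set is properly discontinuous, while the orbit of a character with an elliptic simple curve accumulates. Ng and Tan [NT] found open sets of small Markoff triples on which the Q-conditions fail. For closed surfaces, Souto and Storm [SS] and Lee [Le] showed that proper discontinuity fails along the boundary of quasifuchsian space. To our knowledge, ergodicity was not known on any open subset of the complex character variety of a closed surface.

Our main result, Theorem 2.1, gives a dichotomy in each component. Either the first Q-condition holds in a neighbourhood of a character, or that character lies in the closure of one canonical open set, on which the action is minimal and uniquely ergodic.

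The usual proof of ergodicity [GX], [MW] rests on the fact that the Dehn twist about an elliptic curve is a rotation. Over $\mathbf C$ the characters with an elliptic curve form a null set, so that argument is unavailable. We start instead from a representation onto a Klein four-group, whose restriction to a one-holed torus is the Markoff triple $(0,0,0)$. Commutators of powers of Dehn twists are close to the identity near this point. We show that they approximate all affine symplectic flows on some small ball, and that this property passes to every smaller scale. Lebesgue density points can then be moved to one another with bounded distortion. A second argument, which uses a connection on a bundle over the Markoff cubic, spreads this ball over the whole elliptic locus.

Iterated commutators of maps near the identity were used by Ghys [Gh] and by Loray and Rebelo [LR]. Rebelo and Roeder [RR] applied them near the origin of the Markoff cubic. Our induction on scales is a nonlinear version of the Solovay–Kitaev argument [DN]. Alternating the twist flows of elliptic curves is an idea from the compact case; see [PrX] and [GX].

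We do not obtain the whole conjectural picture. We do not prove that the frontier of our open set has measure zero, nor that its exterior consists of quasifuchsian characters.

Section 2 contains the definitions and statements. Section 3 gives a local criterion for ergodicity, which is verified in §4. Section 5 treats the elliptic locus, and §6 completes the proofs.

## 2. Notation and statements of results

**The character variety.** Let $S$ be a closed oriented surface of genus $g\ge2$, with fundamental group $\Gamma$ and mapping class group $\mathcal{MCG}$. Let $\mathcal X$ be the space of conjugacy classes of irreducible representations $\Gamma\to\mathrm{PSL}(2,\mathbf C)$. It is a complex algebraic orbifold of dimension $n=6g-6$. It has an invariant holomorphic symplectic form $\omega$ [G1], and hence an invariant volume.

There are two components, $\mathcal X_0$ and $\mathcal X_1$, and each is an irreducible variety [G3], [Li]. On $\mathcal X_j$, lifts to $\mathrm{SL}(2,\mathbf C)$ of the standard generators satisfy
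$$\prod_{i=1}^g[A_i,B_i]=(-1)^jI .$$
We write $X_f$ for the Hamiltonian vector field of $f$, so that $X_fh=\{f,h\}$.

**Twist flows.** A *curve* is an essential simple closed curve. The trace $x_\gamma$ of a curve $\gamma$ is a holomorphic function, defined locally up to sign. If $x_\gamma^2\ne4$, orient the axis of $\gamma$ and let $L_\gamma$ be its complex length. Cutting along $\gamma$ and regluing by the motion of complex length $s$ along this axis gives the twist flow $\Phi^\gamma_s$, where $s\in\mathbf C/2\pi i\mathbf Z$. By [G2], this is the Hamiltonian flow of a constant multiple of $L_\gamma$. The Dehn twist about $\gamma$ is
$$\tau_\gamma=\Phi^\gamma_{L_\gamma}.\tag{2.1}$$
The *$\gamma$-twist orbit* of a character is its orbit under all the $\Phi^\gamma_s$.

**Handles and Markoff triples.** Two curves $a,b$ are *dual* if they meet once. They span a one-holed torus $H$, which we call a *handle*. Let $A,B\in\mathrm{SL}(2,\mathbf C)$ lift their holonomies. The triple $(x,y,z)=(\operatorname{tr}A,\operatorname{tr}B,\operatorname{tr}AB)$ is a $\mu$-Markoff triple in the sense of [TWZ]:
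$$x^2+y^2+z^2-xyz=\mu,\qquad \mu=\mu_H=2+\operatorname{tr}[A,B].$$
By [G2], $\mu$ Poisson commutes with $x,y,z$, and for a constant $c_0\neq0$,
$$\{x,y\}=c_0(2z-xy).\tag{2.2}$$

**The elliptic locus.** Put $E_\gamma=\{0\le x_\gamma^2<4\}$. Let $\mathcal E_j$ be the closure in $\mathcal X_j$ of the union of the $E_\gamma$ over all curves $\gamma$. The first Q-condition is

(BQ1) $x_\gamma\notin[-2,2]$ for every curve $\gamma$.

Trace functions are open maps. Hence $\mathcal X_j\setminus\mathcal E_j$ is the interior of the set of characters in $\mathcal X_j$ satisfying (BQ1).

**Theorem 2.1.** *For $j=0,1$, let $\mathcal O_j$ be the set of characters whose $\mathcal{MCG}$-orbit has closure $\mathcal E_j$.*

1. *$\mathcal O_j$ is non-empty, open in $\mathcal X_j$, and dense in $\mathcal E_j$.*
2. *$\mathcal{MCG}$ acts ergodically on $\mathcal O_j$ with respect to the symplectic volume.*
3. *Every invariant Radon measure on $\mathcal O_j$ is a multiple of that volume.*

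**Corollary 2.2.** *Every invariant open set on which $\mathcal{MCG}$ acts properly discontinuously is disjoint from $\mathcal E_0\cup\mathcal E_1$. Every $\mathrm{SO}(3)$ character in $\mathcal X$, and every boundary point of quasifuchsian space, lies in the closure of $\mathcal O_0\cup\mathcal O_1$.*

**Subgroups.** Fix $m\ge1$. Let $\mathcal M$ be the normal subgroup generated by the $m$-th powers of the twists about non-separating curves. For $m=1$ this is $\mathcal{MCG}$.

**Theorem 2.3.** *The action of $\mathcal M$ on $\mathcal O_j$ is minimal, and satisfies (2) and (3) of Theorem 2.1. The same is therefore true of every subgroup of finite index in $\mathcal{MCG}$.*

From now on $j$ and $m$ are fixed, and we work in $\mathcal X_j$.

## 3. A local criterion for ergodicity

Give $\mathbf C^n$ its standard holomorphic symplectic form. Let $\mathcal G$ be a pseudogroup of holomorphic symplectic diffeomorphisms between open subsets of $\mathbf C^n$. In this section $C$ denotes constants depending only on $n$.

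**Maps near the identity.** Suppose the maps $g_i=\mathrm{id}+v_i\in\mathcal G$ are defined on a ball, and $\delta=\sum_i\sup|v_i|$ is small. On a fixed smaller ball, Taylor's formula and Cauchy's estimates give
$$g_1^{\pm1}\circ\dots\circ g_N^{\pm1}=\mathrm{id}\pm v_1\pm\dots\pm v_N+O(\delta^2),\tag{3.1}$$
$$g_1g_2g_1^{-1}g_2^{-1}=\mathrm{id}+(Dv_1\,v_2-Dv_2\,v_1)+O(\delta^3).\tag{3.2}$$
The constant in (3.1) does not depend on $N$. Since $g_1$ is symplectic, we also have, at each point,
$$\operatorname{dist}\big(Dv_1,\mathfrak{sp}(n,\mathbf C)\big)=O(\delta^2).\tag{3.3}$$

**Rich pseudogroups.** Let $\mathfrak a$ be the Lie algebra of vector fields $X(w)=b+Mw$ with $b\in\mathbf C^n$ and $M\in\mathfrak{sp}(n,\mathbf C)$. We regard it as a real vector space, with the supremum norm over the unit ball. Note that $[\mathfrak a,\mathfrak a]=\mathfrak a$.

Let $\kappa\in(0,1/2)$ be a constant, to be fixed in Lemma 3.1. We call $\mathcal G$ *$\eta$-rich on $B(z,r)$* if, for every $X\in\mathfrak a$ with $\|X\|\le1$, some $g\in\mathcal G$ defined on $B(z,r)$ satisfies
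$$\left|\frac{g(z+rw)-z}{r}-w-\eta X(w)\right|\le\kappa\eta\qquad(|w|<1).$$

**Lemma 3.1.** *There are $\kappa,\eta_0>0$ and $\lambda\ge8$, depending only on $n$, with the following property. If $\eta\le\eta_0$ and $\mathcal G$ is $\eta$-rich on $B(z,r)$, then it is $(\eta/2)$-rich on $B(z',r/\lambda)$ for every $z'\in B(z,r/4)$.*

*Proof.* We may assume $z=0$, $r=1$ and $\eta\le\kappa$. Fix a real basis $(e_i)$ of $\mathfrak a$. Write each $e_i$ as a finite sum of brackets of fields of norm at most one. By (3.1) and (3.2), the corresponding products of commutators are maps $u_i=\mathrm{id}+v_i\in\mathcal G$ with
$$|v_i-\eta^2e_i|\le C\kappa\eta^2\quad\text{on }B(0,3/4).$$
By (3.3), the affine Taylor polynomial of $v_i$ at $z'$ is $\eta^2e_i'+O(\eta^4)$, where $e'_i\in\mathfrak a$ and $\|e_i'-e_i\|\le C\kappa$. Fix $\kappa$ so small that the $e_i'$ form a basis, with uniformly bounded coordinate functionals.

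Given $X\in\mathfrak a$ with $\|X\|\le1$, put
$$Y(w)=\frac{\eta}{2\lambda}X\big(\lambda(w-z')\big).$$
Then $\|Y\|\le C\eta$, independently of $\lambda$. Choose integers $N_i$ with $|N_i|\le C/\eta$ and
$$\Big\|\sum N_i\eta^2e'_i-Y\Big\|\le C\eta^2 .$$
Let $g=\prod u_i^{N_i}$. By (3.1), $g=\mathrm{id}+\sum N_iv_i+O(\eta^2)$ on $B(0,1/2)$.

It follows that $g-\mathrm{id}-Y$ is bounded by $C\kappa\eta$ on that ball, and that its value and derivative at $z'$ are $O(\eta^2)$. On $B(z',1/\lambda)$ it is therefore bounded by $C\eta^2+C\kappa\eta/\lambda^2$. After rescaling this ball to the unit ball, the error is at most
$$C\lambda\eta^2+C\kappa\eta/\lambda .$$
This is at most $\kappa\eta/2$ if we first take $\lambda$ large and then $\eta_0$ small. ∎

**Proposition 3.2.** *If $\eta_0$ is small enough, $\eta\le\eta_0$, and $\mathcal G$ is $\eta$-rich on $B(z,r)$, then the following hold for $U=B(z,r/4)$.*

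1. *Every $\mathcal G$-orbit which meets $U$ is dense in $U$.*
2. *Every invariant measurable set is null or conull in $U$.*
3. *Every invariant Radon measure on $U$ is absolutely continuous.*

*Proof.* Put $r_k=r\lambda^{-k}$, $\eta_k=\eta2^{-k}$ and $\delta_k=\eta_kr_k$. By Lemma 3.1, $\mathcal G$ is $\eta_k$-rich on $B(q,r_k)$ for every $q\in U$ and $k\ge1$.

**Claim.** *If $p,q\in U$ and $|p-q|\le\delta_1$, then for each $k\ge1$ there is a $2$-Lipschitz map $g_k\in\mathcal G$, defined on $B(p,\delta_k)$, with $|g_k(p)-q|\le\delta_k$.*

Take $g_1=\mathrm{id}$, and suppose $g_k$ is given. Richness on $B(q,r_{k+1})$ supplies maps within $\kappa\delta_{k+1}$ of any translation of length $\delta_{k+1}$. These maps are $(1+C\eta_{k+1})$-Lipschitz on $B(q,r_{k+1}/2)$.

While the image of $p$ is farther than $\delta_{k+1}$ from $q$, apply such a map directed towards $q$. Each step reduces the distance by at least $\delta_{k+1}/2$, so at most $4\lambda$ steps are needed. Throughout, the image of $B(p,\delta_{k+1})$ stays in $B(q,3\delta_k)$, which lies in $B(q,r_{k+1}/2)$ when $\eta_0$ is small. This defines $g_{k+1}$. Its Lipschitz constant is at most $\exp(C\lambda\sum_l\eta_l)\le2$, which proves the claim.

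In particular,
$$g_k\big(B(p,\delta_k)\big)\subset B(q,3\delta_k).\tag{3.4}$$
The claim shows that a closed invariant set meets $U$ in an open and closed subset of $U$. This gives (1).

The maps $g_k$ preserve volume. By (3.4), a density point of an invariant set cannot be within $\delta_1$ of a density point of its complement in $U$. Since $U$ is connected, (2) follows.

For an invariant Radon measure $\nu$, (3.4) gives $\nu(B(p,\delta_k))\le\nu(B(q,3\delta_k))$. Integrating over $q$ in a small ball gives $\nu(B(p,\delta_k))=O(\delta_k^{2n})$, locally uniformly in $p$. The sequence $\delta_k$ is geometric, so (3) follows. ∎

## 4. Characters near a Klein four-group

**The base point.** Let $K=\{1,\iota_1,\iota_2,\iota_3\}\subset\mathrm{SO}(3)$ be the group generated by the half-turns about the coordinate axes. Let $\chi_i:K\to\{\pm1\}$ be its action on the $i$-th axis. Define $\rho_0:\Gamma\to K$ on standard generators by
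$$(a_1,b_1)\mapsto(\iota_1,\iota_2),\qquad
(a_2,b_2)\mapsto\begin{cases}(\iota_1,\iota_2)&\text{if } j=0,\\(\iota_3,1)&\text{if } j=1,\end{cases}\tag{4.1}$$
and send all other generators to $1$. Lifts of $\iota_1,\iota_2$ have commutator $-I$, so $\rho_0\in\mathcal X_j$. We also write $\chi_i$ for $\chi_i\circ\rho_0$.

A neighbourhood of $\rho_0$ in $\mathcal X_j$ is the quotient by $K$ of a complex symplectic manifold $N$. The tangent space to $N$ at $\rho_0$ is the complexification of
$$V=V_1\oplus V_2\oplus V_3,\qquad V_i=H^1(S;\mathbf R_{\chi_i}).$$
The $V_i$ are mutually orthogonal real symplectic spaces of dimension $2g-2$. On each of them, $\omega$ is a multiple of the twisted intersection form. The $\mathrm{SO}(3)$ characters form a real-analytic submanifold of $N$ tangent to $V$. We use holomorphic Darboux coordinates to identify $N$ with a neighbourhood of $0$ in $V\otimes\mathbf C$.

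Let $\mathcal G$ be the pseudogroup of local diffeomorphisms of $N$ which cover elements of $\mathcal M$.

**The germs $T_\gamma$.** Suppose $\gamma$ is a curve with $\rho_0(\gamma)=\iota_i$. Then $\gamma$ is non-separating, and $x_\gamma$ is a function on $N$ vanishing at $0$. Its linear part $\xi_\gamma$ lies in $V_i^*$. Up to a non-zero constant, $\xi_\gamma$ is the class of $\gamma$ in $H_1(S;\mathbf R_{\chi_i})$.

Write $L_\gamma=\pi i+\ell$. By (2.1), $\tau_\gamma^{2m}=\Phi^\gamma_{2m\ell}$. This map is covered near $0$ by the time-one map $T_\gamma\in\mathcal G$ of a Hamiltonian
$$f(x_\gamma)=c_1x_\gamma^2+O(x_\gamma^4),\qquad c_1\in\mathbf R\setminus\{0\}.$$
The germ $T_\gamma$ fixes $0$, commutes with $K$, and preserves the $\mathrm{SO}(3)$ characters.

**Lemma 4.1.**

1. *The squares $\xi_\gamma^2$ with $\rho_0(\gamma)=\iota_i$ generate the Lie algebra $\operatorname{Sym}^2V_i^*\cong\mathfrak{sp}(V_i)$.*
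2. *For $i\ne k$ there are dual curves $a,b$ with $\rho_0(a)=\iota_i$, $\rho_0(b)=\iota_k$ and $\xi_a,\xi_b\neq0$.*

*Proof.* (1) Choose a handle $H$, with dual curves $a,b$, such that $\chi_i(a)=1$, $\chi_i(b)=-1$, and $\chi_i$ is trivial on $S'=S\setminus H$. The map $H_1(S';\mathbf R)\to H_1(S;\mathbf R_{\chi_i})$ preserves intersections. By counting dimensions, it is an isomorphism. The twisted class of $a$ vanishes, since its double is, up to sign, the class of $\partial S'$.

Let $k\ne i$. If $\chi_k$ is non-trivial on $S'$, every primitive class $c\in H_1(S';\mathbf Z)$ with $\chi_k(c)=-1$ is represented by a curve with holonomy $\iota_i$. If $\chi_k$ is trivial on $S'$, then $\chi_k(a)=-1$. In that case every primitive class is so represented, by taking a band sum with $a$.

In both cases we obtain a spanning set of forms $\xi_\gamma$ in which any two members $\xi,\xi'$ pair non-trivially with some third member $\xi''$. Brackets of squares give $\xi\xi''$ and $\xi'\xi''$. The identity
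$$\{\xi\xi'',\xi'^2\}=2\{\xi,\xi'\}\,\xi'\xi''+2\{\xi'',\xi'\}\,\xi\xi'$$
then gives $\xi\xi'$.

(2) For $(i,k)=(1,2)$ take $a=a_1$ and $b=b_1$. By (4.1), some curve in the second handle has $\chi_1=-1$. Its band sum with $b_1$ has $\chi_1=1$ and meets $a_1$ once. Hence $\xi_a\ne0$, and similarly $\xi_b\ne0$.

All ordered pairs $(\chi_i,\chi_k)$ with $i\neq k$ have the same mod $2$ cup product. By Witt's theorem they lie in one orbit of $\mathrm{Sp}(2g,\mathbf Z/2)$, and hence of $\mathcal{MCG}$. The other cases follow. ∎

**Leading terms.** Consider the group of germs generated by the $T_\gamma$. For $k\ge3$, let $\Lambda_k$ be the set of homogeneous polynomials $h$ of degree $k$ for which this group contains a germ
$$w\mapsto w+X_h(w)+O(|w|^k).$$
These polynomials are real on $V$ and $K$-invariant. Composition shows that $\Lambda_k$ is an additive group. Commutators show that $\{\Lambda_k,\Lambda_l\}\subset\Lambda_{k+l-2}$. Thus the real span $\mathfrak L$ of all the $\Lambda_k$ is a Lie algebra.

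**Lemma 4.2.** *Let $z=(z_1,z_2,z_3)\in V\otimes\mathbf C$, where $\operatorname{Re}z_i$ and $\operatorname{Im}z_i$ are linearly independent for each $i$. Then every holomorphic $2$-jet at $z$ is the jet of an element of $\mathfrak L$.*

*Proof.* **Step 1: $\mathfrak L$ is a sum of multihomogeneous pieces.** Conjugation by $T_\gamma^l$ acts on $\Lambda_k$ through a transvection. This action is polynomial in $l$, and its linear coefficient is a non-zero multiple of $\{\xi_\gamma^2,\cdot\}$. By Lemma 4.1(1), $\mathfrak L$ is therefore a module over $\bigoplus_i\mathfrak{sp}(V_i)$.

For $d=(d_1,d_2,d_3)$ put $P_d=\bigotimes_i\operatorname{Sym}^{d_i}V_i^*$. These modules are irreducible and pairwise non-isomorphic. So
$$\mathfrak L=\bigoplus_{d\in\mathcal D}P_d$$
for some set $\mathcal D$. By $K$-invariance, the three entries of each $d\in\mathcal D$ have the same parity.

Let $\epsilon_i$ be the standard basis of $\mathbf Z^3$. Take two products of powers of linear forms which use non-orthogonal forms in $V_i^*$ and the same forms in the other two factors. Their bracket is non-zero, so
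$$d,d'\in\mathcal D\ \text{ and }\ d_i,d_i'\ge1\quad\Longrightarrow\quad d+d'-2\epsilon_i\in\mathcal D.\tag{4.2}$$

**Step 2: for $i\ne k$, some $d\in\mathcal D$ has $d_i,d_k\ge1$.** Take $a,b$ from Lemma 4.1(2), and consider
$$P=\{f(x_a),f(x_b)\}=f'(x_a)f'(x_b)\{x_a,x_b\}.$$
The last factor vanishes at $0$, since $V_i$ and $V_k$ are orthogonal. It is not identically zero, by (2.2): every irreducible representation of a handle extends to a point of $\mathcal X_j$. Hence the lowest homogeneous part of $P$ is $\xi_a\xi_bB$ with $B\neq0$, and it has degree $p\ge3$.

The operators $\{\xi_a^2,\cdot\}$ and $\{\xi_b^2,\cdot\}$ are nilpotent in each degree. They commute with each other, and with multiplication by $\xi_a\xi_b$. Apply the Campbell–Hausdorff formula to $[T_a,T_b]$. Brackets involving $P$ twice have order at least $2p-2>p$. The leading Hamiltonian of this commutator is therefore
$$\pm\,\xi_a\xi_b\,(1+R)B,$$
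where $R$ is a polynomial without constant term in the two operators. As $R$ is nilpotent, this is a non-zero multiple of $\xi_a\xi_b$.

**Step 3: $\mathcal D$ is large.** Some $d\in\mathcal D$ has all its entries positive. Otherwise Step 2 and parity give $(d_1,d_2,0)$ and $(d_1',0,d_3')$ in $\mathcal D$, with non-zero entries at least two, and (4.2) produces such a triple.

Starting from this $d$, three applications of (4.2) give $4d-(2,2,2)\in\mathcal D$. We may thus assume that all $d_i\ge2$. Then $\mathcal D$ contains
$$\mathcal D'=\Big\{d+\sum_i l_i(d-2\epsilon_i)\;:\;l_1,l_2,l_3\ge1\Big\}.$$
All entries of elements of $\mathcal D'$ are at least five. The vectors $d-2\epsilon_i$ are independent, so no non-zero polynomial vanishes on $\mathcal D'$.

**Step 4: jets.** Near $z$ use coordinates $(t,u)$, where $t_i$ is a linear form on $V_i\otimes\mathbf C$ which does not vanish at $z_i$, and $u$ denotes the associated affine coordinates on the three projective spaces. A function of multidegree $d$ has the form $t^d\varphi(u)$.

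Let $d\in\mathcal D'$. Choose a linear form $\psi$ on $V_1\otimes\mathbf C$ which vanishes at $\bar z_1$ but not at $z_1$. Any $2$-jet of $t^d\varphi(u)$ at $z$ is the jet of a complex polynomial $F=\psi^3F_0$ of multidegree $d$, since $F_0$ has degree at least two in each factor. The polynomial $\bar F$ with conjugate coefficients has zero $2$-jet at $z$. So $F+\bar F\in P_d$ has the prescribed jet.

Finally, the $2$-jets of the monomials $t^d$, for $d\in\mathcal D'$, span all $2$-jets in $t$, because no non-zero polynomial of degree at most two vanishes on $\mathcal D'$. The lemma follows. ∎

**Proposition 4.3.** *There is a non-empty open set $U\subset\mathcal X_j$ on which the three conclusions of Proposition 3.2 hold for $\mathcal M$, and which meets $E_a$ for some non-separating curve $a$.*

*Proof.* Let $a=a_1$. Choose $z$ as in Lemma 4.2 with $\xi_a(z)$ real; this is possible because $\dim V_1\ge2$. By that lemma there are $h_i\in\Lambda_{k_i}$ whose Hamiltonian fields have $1$-jets at $z$ forming a real basis of $\mathfrak a$. Let $g_i$ be corresponding germs. In coordinates magnified by $1/r$,
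$$g_i=\mathrm{id}+r^{k_i-2}X_{h_i}+O(r^{k_i-1})$$
on a fixed ball about $z$, as $r\to0$.

Let $X\in\mathfrak a$ with $\|X\|\le1$, and let $s$ be small. There is a real combination $h=\sum t_ih_i$, with coefficients bounded independently of $X$ and $s$, such that $X_h$ becomes $X+O(s)$ when $B(z,s)$ is rescaled to the unit ball. Let $N_i$ be an integer nearest to $\eta t_i/r^{k_i-2}$. For $r\le\eta$, (3.1) gives
$$\prod g_i^{N_i}=\mathrm{id}+\eta X_h+O(\eta^2+r).$$
After rescaling $B(z,s)$, this map is
$$\mathrm{id}+\eta X+O\big(\eta s+(\eta^2+r)/s\big).$$
Choose first $s$, then $\eta$, then $r$ small enough. Then $\mathcal G$ is $\eta$-rich on $B(rz,rs)$.

Since all $z_i\ne0$, we may assume that this ball injects into $\mathcal X_j$. Let $U$ be the image of $B(rz,rs/4)$, and apply Proposition 3.2.

The functions $x_a(rw)/r$ converge to the non-constant function $\xi_a(w)$. For small $r$, Hurwitz's theorem gives a point of $U$ at which $x_a=r\xi_a(z)\in(-2,2)$. ∎

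## 5. The elliptic locus

We shall use two published facts.

* Faithful representations are dense in $\mathcal X$ (DeBlois and Kent [DK]).
* The $\mathrm{SL}(2,\mathbf C)$ character ring of a compact orientable surface with boundary is generated by the traces of finitely many simple closed curves, boundary curves included (Goldman and Xia [GX]).

The set $E_\gamma$ has pure real dimension $2n-1$. Thus a proper complex subvariety of $\mathcal X_j$ meets it in a nowhere dense set.

**Lemma 5.1.** *Let $Y$ be closed and invariant under a positive power of $\tau_\delta$, and let $\sigma\in Y\cap E_\delta$. Suppose $Y$ contains a holomorphic disc through $\sigma$ on which $x_\delta$ is non-constant. Then $Y$ contains the $\delta$-twist orbit of $\sigma$.*

*Proof.* Write $L_\delta(\sigma)=i\theta$. Choose multiples $n_k\to\infty$ of the given power with $n_k\theta\to0$ modulo $2\pi$. Let $s\in\mathbf C$. By the open mapping theorem, the disc contains points $\sigma_k\to\sigma$ with $L_\delta(\sigma_k)=i\theta+s/n_k$. By (2.1), $\tau_\delta^{n_k}\sigma_k\to\Phi^\delta_s\sigma$. ∎

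If $L_\delta$ is a coordinate on the disc, then $\sigma_k$ depends holomorphically on $s$, and the convergence is locally uniform in $s$.

**Lemma 5.2.** *Suppose the curves $\alpha,\beta$ have intersection number $q>0$, and $x_\alpha^2(\sigma)\ne4$. Then*
$$x_\beta(\Phi^\alpha_s\sigma)=\sum_{|l|\le q}p_l(\sigma)e^{ls/2},$$
*where the $p_l$ are locally holomorphic. If $\sigma$ is faithful, then $p_q(\sigma)\ne0$.*

*Proof.* Put the curves in minimal position and cut $\beta$ at its crossings with $\alpha$. This writes $\beta$ as a product of elements $w_1,\dots,w_q\notin\langle\alpha\rangle$. In an eigenbasis for $\sigma(\alpha)$, twisting inserts a diagonal matrix with entries $e^{\pm s/2}$ at each crossing. This gives the formula, and shows that $p_q$ is a product of one matrix entry from each $\sigma(w_i)$.

If such an entry vanishes, then $\sigma(\alpha)$ and $\sigma(w_i\alpha w_i^{-1})$ share a fixed point, so they generate a solvable group. But $\alpha$ and $w_i\alpha w_i^{-1}$ generate a free group of rank two. ∎

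**Lemma 5.3.** *The union of the $E_\gamma$ over non-separating $\gamma$ is dense in $\mathcal E_j$.*

*Proof.* Let $\alpha$ be separating, and let $O$ be an open set meeting $E_\alpha$. Choose a non-separating curve $\beta$ crossing $\alpha$. By Lemma 5.2, there is $\sigma\in O\cap E_\alpha$ with $dL_\alpha\ne0$ and $p_q(\sigma)\ne0$.

On the $\alpha$-twist orbit of $\sigma$, the function $x_\beta^2$ is a non-constant Laurent polynomial in $e^s$. It therefore takes a value in $(0,4)$. By the proof of Lemma 5.1 and Hurwitz's theorem, it takes that value on $\tau_\alpha^{k}O$ for some $k$. So $O$ meets $E_{\beta'}$ for a twisted image $\beta'$ of $\beta$. ∎

Now fix a closed $\mathcal M$-invariant set $Y\subset\mathcal X_j$. For non-separating $\gamma$, put
$$Y_\gamma=\{\sigma\in E_\gamma:\ Y\text{ contains the $\gamma$-twist orbit of }\sigma\}.$$
This set is closed in $E_\gamma$.

For a handle $H$, an *$H$-modification* of a character keeps the representation of $S\setminus H$ fixed, and replaces $(A,B)$ by another pair with the same commutator in $\mathrm{SL}(2,\mathbf C)$.

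**Lemma 5.4.** *Let $\gamma,\delta$ be dual curves spanning $H$. Suppose $\sigma\in Y_\gamma$ and $\mu_H(\sigma)\notin\mathbf R$. Then every $H$-modification of $\sigma$ in $E_\gamma$ lies in $Y_\gamma$, and every $H$-modification in $E_\delta$ lies in $Y_\delta$.*

*Proof.* Let $\mathcal L$ be the set of pairs $(A,B)$ with the given commutator. It is a principal $\mathbf C^*$-bundle over the surface of $\mu$-Markoff triples, and its fibres are the orbits of $X_\mu$. The twist flows of $\gamma$ and $\delta$ act on $\mathcal L$ and commute with $X_\mu$.

Write $x=x_\gamma$, $y=x_\delta$ and $D=2z-xy$. Then
$$D^2=4\mu+x^2y^2-4x^2-4y^2 .\tag{5.1}$$
This does not vanish on the real square $Q=(-2,2)^2$. A choice of square root therefore embeds $Q$ in the surface of triples. Let $\mathcal L_Q$ be the part of $\mathcal L$ over this copy of $Q$.

For fixed $x\in(-2,2)$, the triples form the smooth conic $y^2+z^2-xyz=\mu-x^2$, on which the $\gamma$-twist flow is transitive. So every $\gamma$-twist orbit in $\mathcal L$ with $x\in(-2,2)$ meets $\mathcal L_Q$, and $y$ is non-constant on it. The same holds with $\gamma$ and $\delta$ exchanged. By Lemma 5.1, the preimages of $Y_\gamma$ and $Y_\delta$ in $\mathcal L_Q$ coincide. Call this non-empty closed set $Z$. It suffices to prove that $Z=\mathcal L_Q$.

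By (2.2), the fields
$$F=\frac{X_x}{c_0D},\qquad F'=-\frac{X_y}{c_0D}$$
project to $\partial/\partial y$ and $\partial/\partial x$. They define a connection on $\mathcal L_Q$. They are tangent to twist orbits, so $Z$ is invariant under parallel transport along horizontal and vertical segments of $Q$.

We have $[X_x,X_y]=c_0X_D$, and $\partial D/\partial\mu=2/D$ by (5.1). Since $[F,F']$ annihilates $x$ and $y$, it follows that
$$[F,F']=-\frac{2}{c_0D^3}\,X_\mu .$$
The holonomy around a rectangle $R\subset Q$ is thus the flow of $X_\mu$ for the complex time
$$\pm\frac2{c_0}\iint_R\frac{dx\,dy}{D^3}.$$
On $Q$, the imaginary part of $D^2$ is a non-zero constant, and its real part is non-constant. So the argument of $D^{-3}$ takes an interval of values, and the times given by small rectangles generate a dense subgroup of $\mathbf C$. Since $Z$ is closed, it contains a whole fibre. By parallel transport, $Z=\mathcal L_Q$. ∎

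**Lemma 5.5.** *Let $\gamma$ be non-separating. For all but finitely many $t$, the hypersurface $W=\{x_\gamma^2=t^2\}$ is irreducible, and the fields $X_{x_\gamma}$ and $X_{\mu_H}$, for handles $H\supset\gamma$, span its tangent space on a non-empty Zariski open subset.*

*Proof.* Take standard generators with $a_1=\gamma$. Consider the lifted representations with $\operatorname{tr}A_1=t\neq\pm2$ and $\operatorname{tr}[A_2,B_2]\ne\pm2$. Forgetting $(A_2,B_2)$ is a submersion onto a Zariski open subset of
$$\{A_1:\operatorname{tr}A_1=t\}\times\mathrm{SL}(2,\mathbf C)^{2g-3}.$$
Its fibres are $\mathbf C^*$-bundles over irreducible cubic surfaces, so they are connected. These representations therefore form a connected manifold. The locus $\operatorname{tr}[A_2,B_2]=\pm2$ contains a component of $W$ for only finitely many $t$. This proves irreducibility.

For the spanning property, take a faithful $\sigma$ at which $\gamma$, and the finitely many generating curves of $S\setminus\gamma$, are not parabolic. Let $v$ be a tangent vector at $\sigma$ annihilated by $dx_\gamma$ and by all the $d\mu_H$.

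Let $\alpha$ be a non-peripheral generating curve. Arcs joining the two boundary components of $S\setminus\gamma$ fill that surface. So there is a handle $H\supset\gamma$ whose boundary crosses $\alpha$. Each $\tau_\alpha^kH$ is also a handle containing $\gamma$. Apply Lemma 5.2 to $\beta=\partial H$ with $s=kL_\alpha$, and differentiate along $v$:
$$\sum_l\Big(dp_l(v)+\tfrac12kl\,p_l\,dL_\alpha(v)\Big)e^{klL_\alpha/2}=0\qquad(k\in\mathbf Z).$$
As $\sigma(\alpha)$ is not parabolic and has infinite order, the numbers $e^{lL_\alpha/2}$ are distinct. The sequences $e^{klL_\alpha/2}$ and $ke^{klL_\alpha/2}$ are therefore linearly independent. Since $p_q\ne0$, we get $dL_\alpha(v)=0$.

Hence $v$ preserves the character of $S\setminus\gamma$ to first order. By the Mayer–Vietoris sequence, $v$ is a multiple of the twist field $X_{x_\gamma}$. Taking symplectic orthogonals, our fields span $\ker dx_\gamma$ at $\sigma$.

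Finitely many handles suffice for this, so it holds on a non-empty Zariski open subset of $\mathcal X_j$. That subset meets $W$ for all but finitely many $t$. ∎

**Proposition 5.6.** *If the interior of $Y$ meets $E_\gamma$ for some non-separating $\gamma$, then $Y\supset\mathcal E_j$.*

*Proof.* Choose $t\in(0,2)$ as in Lemma 5.5 such that $W$ meets the interior of $Y$. By Lemma 5.1, $Y_\gamma\cap W$ has non-empty interior in $W$. Let $A$ be the closure of that interior.

The $\gamma$-twist flow preserves $A$. Let $H\supset\gamma$ be a handle. The function $\mu_H$ is non-constant on $W$, so $\{\mu_H\notin\mathbf R\}$ is open and dense in $W$. The flow of $X_{\mu_H}$ preserves $W$ and $\mu_H$, and acts by $H$-modifications. By Lemma 5.4 it preserves $Y_\gamma\cap W\cap\{\mu_H\notin\mathbf R\}$, and hence it preserves $A$.

Let $W'$ be the set of smooth points of $W$ at which these fields span. It is connected and dense in $W$. The set $A\cap W'$ is non-empty and closed in $W'$. It is also open, by invariance under the flows. Therefore $W\subset Y_\gamma$.

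Now let $\delta$ be dual to $\gamma$, spanning a handle $H$. Every character with $\mu_H\notin\mathbf R$ has an $H$-modification in $W$. By Lemma 5.4,
$$E_\gamma\cap\{\mu_H\notin\mathbf R\}\subset Y_\gamma,\qquad E_\delta\cap\{\mu_H\notin\mathbf R\}\subset Y_\delta .$$
The functions $x_\gamma$ and $\mu_H$ are independent, so the locus where both are real has real codimension at least two. The same holds for $\delta$. Taking closures gives $Y_\gamma=E_\gamma$ and $Y_\delta=E_\delta$.

Any two non-separating curves are joined by a chain in which consecutive curves are dual. Repeating the last argument along such a chain shows that $E_\delta\subset Y$ for every non-separating $\delta$. Lemma 5.3 completes the proof. ∎

## 6. Proofs of the main results

**Proof of Theorems 2.1 and 2.3.** Take $U$ from Proposition 4.3 and put $\mathcal O=\mathcal MU$.

The set $U$ contains a character with an elliptic curve, and the orbit of this character is dense in $U$. Hence $\mathcal O\subset\mathcal E_j$. Proposition 5.6, applied to $Y=\overline{\mathcal O}$, gives $\overline{\mathcal O}=\mathcal E_j$.

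Every $\mathcal M$-orbit in $\mathcal O$ is dense in $U$, hence in $\mathcal O$, and hence in $\mathcal E_j$. Conversely, an orbit with closure $\mathcal E_j$ meets $U$. So the open set $\mathcal O$ is exactly the set of characters whose $\mathcal M$-orbit has closure $\mathcal E_j$.

An invariant measurable set is null or conull in $U$, and therefore in $\mathcal O$. Thus $\mathcal M$ acts ergodically on $\mathcal O$. An invariant Radon measure on $\mathcal O$ is absolutely continuous on $U$, and therefore on $\mathcal O$. Its density is invariant, so it is constant by ergodicity.

For $m=1$ this proves Theorem 2.1. For general $m$, the subgroup $\mathcal M$ is normal, so the description of $\mathcal O$ by orbit closures shows that $\mathcal O$ is $\mathcal{MCG}$-invariant. It is a non-empty open subset of $\mathcal O_j$, on which $\mathcal{MCG}$ acts minimally. Hence $\mathcal O=\mathcal O_j$. Every subgroup of finite index contains $\mathcal M$ for some $m$, and Theorem 2.3 follows. ∎

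**Proof of Corollary 2.2.** An open set which meets $\mathcal E_j$ also meets $\mathcal O_j$, where orbits are not discrete. This gives the first statement.

An irreducible $\mathrm{SO}(3)$ character sends some standard generator to an elliptic element. Geometrically finite groups are dense in the boundary of quasifuchsian space [CH], and each such boundary group has a parabolic simple curve. All these characters violate (BQ1). So they and their limits lie in $\mathcal E_0\cup\mathcal E_1=\overline{\mathcal O_0\cup\mathcal O_1}$. ∎
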